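# Thinness of matrix groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$, no algorithm decides whether finitely many given matrices generate a subgroup of finite index in $\mathrm{SL}_n(\mathbb Z)$. This remains true when the subgroup is promised to be Zariski dense and to map onto every finite quotient, and only one generator varies. The same holds for arithmetic subgroups of all $\mathbb Q$-simple groups of $\mathbb Q$-rank at least four, and for $\mathrm{SO}(n,1;\mathbb Z)$ with $n\ge4$. The rank one case rests on a new criterion for undecidable subgroup membership in terms of the Bieri–Neumann–Strebel invariant. The criterion also shows that membership is undecidable in $\mathrm{SO}(4,1;\mathbb Z)$ and in $\mathrm{SL}_3(\mathbb Z[i])$.

## 1. Introduction

Let $\Gamma$ be an arithmetic subgroup of a linear algebraic $\mathbb Q$-group $G$. The *arithmeticity problem* asks whether a given finite subset of $\Gamma$ generates a subgroup of finite index. A Zariski dense subgroup of infinite index is called *thin*. Telling thin groups from arithmetic ones is a basic problem about monodromy groups and discrete subgroups of Lie groups [Sa, KDK]. Even individual examples have required substantial work [BrT, SV].

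### Previous results

De Graaf, Detinko and Flannery [GDF] proved that the problem is decidable for solvable $G$, and suggested that it is undecidable for $G=\mathrm{SL}_n$. That case is recorded as open in [DF]. Zariski density is decidable, and there are algorithms for the congruence quotients of dense subgroups [DFH1, DFH2].

Mihailova [Mih] showed that subgroup membership is undecidable in $F_2\times F_2$, and hence in $\mathrm{SL}_4(\mathbb Z)$. Miller [Mi1] used her construction to show that generation and finite index are undecidable in products of free groups. This settles the arithmeticity problem for $\mathrm{SL}_2\times\mathrm{SL}_2$. It does not settle it for $\mathrm{SL}_4$, where all these subgroups lie in a proper algebraic subgroup.

Recent undecidability results concern stabilizers in matrix groups [BK], freeness of matrix groups [YZ], and membership in right-angled Artin groups and mapping class groups [Ka]. To my knowledge, the arithmeticity problem was not known to be undecidable for any simple $G$. Nor was membership known to be undecidable in any rank one lattice, or in $\mathrm{GL}_3$ of any number field.

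### New results

We write $\mathrm{SO}(p,q)$ and $\mathrm{Spin}(p,q)$ for the $\mathbb Q$-groups of the diagonal quadratic form with entries $\pm1$. We write $\mathrm{SU}(p,q)$ for the $\mathbb Q$-group of the corresponding Hermitian form over $\mathbb Q(i)$.

**Theorem A.** *Let $G$ be a connected, almost $\mathbb Q$-simple algebraic $\mathbb Q$-group. Assume one of the following.*

* *(a) The $\mathbb Q$-root system of $G$ has rank at least $4$, or has type $A_3$ or $B_3$.*
* *(b) There is a nontrivial $\mathbb Q$-homomorphism from $\mathrm{Spin}(4,1)$ or $\mathrm{SU}(3,1)$ to $G$.*

*Let $\Gamma\le G(\mathbb Q)$ be arithmetic. Then there are a finitely generated subgroup $H<\Gamma$ and a computable sequence $g_1,g_2,\dots\in\Gamma$ with these properties.*

1. *$H$ maps onto every finite quotient of $\Gamma$ and is Zariski dense in $G$.*
2. *If the $m$-th Turing machine halts, then $\langle H,g_m\rangle=\Gamma$.*
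3. *Otherwise $\langle H,g_m\rangle\cong H*\mathbb Z$, and this subgroup is thin.*

So both the arithmeticity problem and the problem of deciding whether a finite set generates $\Gamma$ are undecidable. The theorem covers:

* $\mathrm{SL}_n(\mathbb Z)$ for $n\ge4$, and $\mathrm{Sp}_{2g}(\mathbb Z)$ for $g\ge4$;
* all simple Chevalley groups of rank at least $4$ over rings of integers of number fields;
* $\mathrm{SO}(p,q;\mathbb Z)$ for $p\ge q\ge1$, $p+q\ge5$ and $(p,q)\ne(3,2)$;
* $\mathrm{SU}(n,1;\mathbb Z[i])$ for $n\ge3$.

**Theorem B.** *Each of $\mathrm{SO}(4,1;\mathbb Z)$ and $\mathrm{SU}(2,1;\mathbb Z[i])$ has a finitely generated subgroup with undecidable membership problem. Hence so does $\mathrm{SL}_3(\mathbb Z[i])$. The arithmeticity problem is undecidable for Zariski dense subgroups of $\mathrm{SU}(2,1;\mathbb Z[i])$.*

For $\mathrm{SO}(n,1;\mathbb Z)$ the threshold $n=4$ is sharp for both problems (Section 9).

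The proof has two parts. Sections 2–4 turn a membership question in a subgroup $\Delta<\Gamma$ into a generation question in $\Gamma$. We multiply the generators of $\Gamma$ on both sides by elements of $\Delta$. In one case these factors can be removed again, and in the other they force a free product. Rank one lattices contain no $F_2\times F_2$, so they need a new source of undecidability. This is Theorem C in Section 5, which is applied in Sections 6–8.

We use these standard facts [PR]. Arithmetic groups are finitely generated, residually finite and virtually torsion-free. A $\mathbb Q$-homomorphism carries a finite-index subgroup of an arithmetic group into any given arithmetic subgroup of the target, and isogenies preserve arithmeticity. The groups $\Gamma$ above are Zariski dense by Borel's density theorem.

## 2. From membership to generation

An **$R$-pair** on a group $\Delta$ is an epimorphism $\pi=(\pi_1,\pi_2):\Delta\to R\times R$ whose equalizer
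$$\mathrm{Eq}(\pi)=\{\delta:\pi_1(\delta)=\pi_2(\delta)\}$$
is finitely generated. We say that $\Delta$ has **property (M)** if some finite-index subgroup carries an $F_2$-pair. The basic example is $F_2\times F_2$.

**Lemma 2.1.** *Let $\pi$ be an $R$-pair on $\Delta$.*

1. *Let $Q=R/\langle\langle r_1,\dots,r_n\rangle\rangle$. Then $\pi$ induces a $Q$-pair, whose equalizer is generated by $\mathrm{Eq}(\pi)$ and lifts of the $(r_j,1)$.*
2. *Let $\Delta_1\le\Delta$ and $R_1\le R$ have finite index, with $R_1\times R_1\subset\pi(\Delta_1)$. Then $\pi$ restricts to an $R_1$-pair on $\Delta_1\cap\pi^{-1}(R_1\times R_1)$.*

*Proof.* The group $\mathrm{Eq}(\pi)$ contains $\ker\pi$ and maps onto the diagonal. The diagonal and the $(r_j,1)$ generate the fibre product $R\times_QR$, as in [Mih]. This proves (1). In (2), the new equalizer has finite index in the old one. ∎

The group $F_2$ has finite-index subgroups of arbitrarily large rank. So (M) is a commensurability invariant, and a group with (M) virtually carries a $Q$-pair for every finitely presented $Q$.

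Let $\Delta\le\Gamma$. Call $a_1,\dots,a_k\in\Gamma$ **free over $\Delta$** if
$$b_1\delta_1b_2\cdots\delta_{r-1}b_r\notin\Delta\tag{2.1}$$
for all $r\ge1$, all $b_i\in\{a_1^{\pm1},\dots,a_k^{\pm1}\}$ and all $\delta_i\in\Delta\setminus\{1\}$. This condition allows relations among the $a_j$ themselves. In particular, they may generate $\Gamma$.

**Proposition 2.2.** *Let $\Gamma\le\mathrm{GL}_N(\mathbb Q)$ have a finite generating set that is free over a subgroup $\Delta$ with property (M). Then the conclusions of Theorem A hold for $\Gamma$, with $G$ its Zariski closure.*

*Proof.* By the Novikov–Boone theorem [Mi2], there are a finitely presented group $Q_0$ and a computable sequence of words $\bar w_m$ such that $\bar w_m=1$ in $Q_0$ exactly when the $m$-th machine halts. Let $Q_1$ be Higman's group [Hi]. It is finitely presented, has no proper finite-index subgroup, and contains an element $\bar z$ of infinite order. Put $Q=Q_0\times Q_1$.

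Condition (2.1) passes to subgroups of $\Delta$. So we may assume that $\Delta$ carries a $Q$-pair $\pi$. Put $M=\mathrm{Eq}(\pi)$. The function $\delta\mapsto\pi_1(\delta)\pi_2(\delta)^{-1}$ is constant on each coset $\delta M$.

Choose $z,w_m\in\Delta$ with $\pi(z)=(\bar z,1)$ and $\pi(w_m)=(\bar w_m,1)$. By fixing lifts of the generators of $Q_0$, we make the sequence $w_m$ computable. Then
$$w_m\in M\iff\text{the $m$-th machine halts}.\tag{2.2}$$
Let $a_1,\dots,a_k$ be the given generators, and define
$$x_j=z^{-2j}a_jz^{2j+1},\qquad H=\langle M,x_1,\dots,x_k\rangle,\qquad g_m=w_m^{-1}x_1z\,w_m .$$
The group $H$ is finitely generated, and $\langle H,z\rangle=\Gamma$.

*Proof of (1).* Let $K\supset H$ have finite index in $\Gamma$. Then $K\cap\Delta$ contains $\ker\pi$, so it is the preimage of a finite-index subgroup of $Q\times Q$. That subgroup contains $Q_1\times1$. Hence $z\in K$ and $K=\Gamma$. Thus $H$ maps onto every finite quotient of $\Gamma$. (Groups without finite quotients are used similarly in [BG].)

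In particular, $H$ and $\Gamma$ have the same reduction modulo almost every prime. An integer polynomial that vanishes on $H$ therefore vanishes on $\Gamma$. So $H$ is Zariski dense.

*Proof of (2).* If the machine halts, then $w_m\in H$. Hence $z\in\langle H,g_m\rangle$, and this group is $\Gamma$.

*Proof of (3).* Suppose $\bar w_m\ne1$. Put $x_0=g_m$ and $a_0=a_1$. Then $x_j=\alpha_j^{-1}a_j\beta_j$ for $0\le j\le k$, where
$$(\alpha_0,\beta_0)=(z^2w_m,\ z^4w_m),\qquad(\alpha_j,\beta_j)=(z^{2j},\ z^{2j+1})\quad(j\ge1).$$
These $2k+2$ elements lie in distinct left cosets of $M$.

An element of the abstract free product $M*F(x_0,\dots,x_k)$ outside $M$ has the form
$$\mu_0y_1\mu_1\cdots y_r\mu_r,\qquad r\ge1,\quad y_i\in\{x_j^{\pm1}\},\quad\mu_i\in M,$$
with $\mu_i\ne1$ whenever $y_{i+1}=y_i^{-1}$. Substitute the expressions for the $x_j$. Between consecutive letters $a_j^{\pm1}$ we get an element $\beta\mu_i\alpha^{-1}\in\Delta$, where $\alpha,\beta$ are among the $2k+2$ elements above.

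If $\beta\mu_i\alpha^{-1}=1$, then $\beta M=\alpha M$, so $\alpha=\beta$. This forces $y_{i+1}=y_i^{-1}$ and $\mu_i=1$, which was excluded. By (2.1), the image of our element lies outside $\Delta$.

Therefore $\langle H,g_m\rangle=M*F_{k+1}\cong H*\mathbb Z$, and this group meets $\Delta$ in $M$. It does not contain $z$, so it is a proper subgroup. By the proof of (1), it has infinite index. ∎

## 3. Generating sets that are free over a subgroup

Let $G$ and $\Gamma$ be as in Theorem A, and let $(e,X,f)$ be a rational $\mathfrak{sl}_2$-triple in the Lie algebra $\mathfrak g$. Let $k$ be the multiplicity of the largest eigenvalue of $\operatorname{ad}X$. Put $V=\bigwedge^k\mathfrak g_{\mathbb R}$, and fix a Euclidean norm on $V$. For $g\in G(\mathbb R)$, let $\|g\|_V$ be the operator norm on $V$. It is at least $1$, since $G$ acts with determinant $1$.

The largest eigenvalue $d$ of $X$ on $V$ is simple. Let $v$ be a unit eigenvector for it. Let $\varphi\in V^*$ be a unit functional that vanishes on all eigenspaces except the one for $-d$. Define
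$$\Phi(g)=\varphi(gv).$$

Let $P_X\le G$ be the parabolic subgroup whose Lie algebra is the sum of the nonnegative eigenspaces of $\operatorname{ad}X$. It preserves the line through $v$ and the hyperplane $\ker\varphi$. The Weyl element $w$ of the triple sends $v$ to the lowest eigenspace. Hence
$$\Phi(1)=0,\qquad \Phi\text{ vanishes nowhere on }P_XwP_X.\tag{3.1}$$

The next lemma is a ping-pong argument in the tradition of [MS]. Its hypothesis is a form of the uniform transversality used in [DGK].

**Lemma 3.1.** *Suppose $1\ne\Delta\le\Gamma$ and there is $c>0$ with*
$$|\Phi(\delta)|\ge c\|\delta\|_V\qquad\text{for all }\delta\in\Delta\setminus\{1\}.\tag{3.2}$$
*Then $\Gamma$ has a finite generating set that is free over $\Delta$.*

*Proof.* The set $O=\{s\in G:\Phi(s)\Phi(s^{-1})\ne0\}$ is nonempty, Zariski open and symmetric. For each $\gamma\in\Gamma$, the set $O\cap\gamma O$ meets $\Gamma$. So $\gamma$ is a product of two elements of $O\cap\Gamma$. Hence $\Gamma$ has a finite symmetric generating set $S\subset O$.

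Choose an integer $N\ge1$ with $u=\exp(Ne)\in\Gamma$. By the representation theory of $\mathfrak{sl}_2$, we have $e^{d+1}=0$ on $V$, and $e^d$ is a nonzero multiple of $v\otimes\varphi$. Put $a_s=u^nsu^{-n}$ for $s\in S$. These elements generate $\Gamma$. As $n\to\infty$, the operator $n^{-2d}a_s$ converges to a nonzero multiple of $v\otimes\varphi$, because $\Phi(s)\ne0$.

Note that $c\le1$. Consider the nonempty cones
$$C=\{x\ne0:|\varphi(x)|\ge\tfrac c3\|x\|\},\qquad U=\{ty:t\ne0,\ \|y-v\|\le\tfrac c2\}.$$
If $\|y-v\|\le c/2$ and $\delta\in\Delta\setminus\{1\}$, then $\|y\|\le3/2$ and $|\varphi(\delta y)|\ge\frac c2\|\delta\|_V$. So $\delta$ maps $U$ into $C$ and multiplies norms on $U$ by at least $c/3$. For large $n$, every $a_s$ maps $C$ into $U$ and multiplies norms on $C$ by at least $6/c$.

A product $W$ as in (2.1) therefore maps $C$ into $U$ and multiplies norms by at least $6/c$. For any $\delta\in\Delta$, trivial or not, $\delta W$ at least doubles norms on $C$. Hence $\delta W\ne1$, so $W\notin\Delta$. ∎

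To prove Theorem A, it now suffices to find a triple and a subgroup $\Delta\le\Gamma$ that has (M) and satisfies (3.2).

## 4. Proof of Theorem A in case (a)

### A copy of $\mathrm{SL}_4$

Put $J=\mathrm{diag}(1,1,-1,-1)$. We claim that there is a $\mathbb Q$-homomorphism $\iota:\mathrm{SL}_4\to G$ with finite kernel such that the eigenvalues of $J$ on $\mathfrak g$ lie in $[-2,2]$. For $G=\mathrm{SL}_n$, the standard inclusion works.

In general, by [BT, Théorème 7.2], $G$ contains a $\mathbb Q$-split subgroup whose maximal torus is a maximal $\mathbb Q$-split torus of $G$ and whose roots are the non-multipliable $\mathbb Q$-roots. We take $\iota$ from a closed subsystem of type $A_3$.

In types $C_n$ and $BC_n$ with $n\ge4$, use the roots $\epsilon_i-\epsilon_j$ with $i,j\le4$. Then $J=(1,1,-1,-1,0,\dots,0)$, and the bound is clear.

In all other types allowed by (a), there is such a subsystem consisting of long roots. Then $J=\alpha^\vee+\beta^\vee$ for orthogonal long roots $\alpha,\beta$. The roots $\pm\alpha,\pm\beta$ take the values $\pm2$ on $J$. Every other root pairs with each of $\alpha^\vee,\beta^\vee$ in $\{-1,0,1\}$. This proves the claim.

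### The function $\Phi$

Use the image of the triple $(E_{14},X,E_{41})$, where $X=\mathrm{diag}(1,0,0,-1)$. Since $2X$ is a sum of two commuting conjugates of $J$, the largest eigenvalue of $\operatorname{ad}X$ is $2$. So $d=2k$.

The upper triangular subgroup of $\mathrm{SL}_4$ and the middle block $\mathrm{SL}_2$ both map into $P_X$. Hence $v$ is a highest weight vector for $\mathrm{SL}_4$, with weight $t\mapsto t_1^at_4^{-b}$ for some integers $a,b\ge0$. Evaluating on $X$ gives $a+b=2k$.

The functions $\Phi(\iota(l))$ and $l_{41}^a\,((l^{-1})_{41})^b$ are both bi-invariant under the upper unitriangular group. Under right multiplication by diagonal matrices, both transform by the weight of $v$. The big Bruhat cell is dense, so
$$\Phi(\iota(l))=c_0\,l_{41}^a\,((l^{-1})_{41})^b.\tag{4.1}$$
Here $c_0\ne0$ by (3.1).

### The subgroup $\Delta$

For a $2\times2$ matrix $Y$, put $\lambda(Y)=Y_{11}+Y_{12}+Y_{21}-Y_{22}$. Since $\lambda(I)=0$, we can identify $M_2(\mathbb Q)$ with $\mathbb Q^4$ so that the first basis vector is $I$ and the last coordinate is $\lambda$. Define $\tau:\mathrm{SL}_2\times\mathrm{SL}_2\to\mathrm{SL}_4$ by $\tau(g,h)Y=gYh^{-1}$. Then
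$$\tau(g,h)_{41}=\lambda(gh^{-1}).$$
The element $\mathrm{diag}(1,-1)$ of either copy of $\mathfrak{sl}_2$ maps to a conjugate of $J$. So the singular value decomposition gives
$$\|\iota\tau(g,h)\|_V\le C_1(\|g\|\|h\|)^{2k}.\tag{4.2}$$

Take a Schottky group $A<\mathrm{SL}_2(\mathbb Z)$ of rank two whose Schottky discs are bounded. Large powers of two hyperbolic elements with no common fixed point generate such a group. For $g\in A\setminus\{1\}$, the numbers $g(\infty)=g_{11}/g_{21}$ and $g^{-1}(\infty)=-g_{22}/g_{21}$ are uniformly bounded. Since $|g_{21}|\ge1$ and $\det g=1$, we get $\|g\|\le C_2|g_{21}|$. Thus, uniformly in $g\ne1$,
$$\begin{pmatrix}1&n\\0&1\end{pmatrix}g\begin{pmatrix}1&-n\\0&1\end{pmatrix}=-n^2g_{21}\big(E_{12}+O(1/n)\big).$$

Let $A_1$ be this conjugate of $A$, and let $A_2$ be its transpose. We have $\lambda(E_{12})=\lambda(E_{21})=\lambda(E_{12}E_{21})=1$. So for large $n$,
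$$|\lambda(gh^{-1})|\ge\tfrac12\|g\|\|h\|\qquad\text{for all }(g,h)\in(A_1\times A_2)\setminus\{(1,1)\}.$$
Apply this to $(g,h)$ and to its inverse. By (4.1) and (4.2), there is $c>0$ such that $|\Phi(\iota\tau(g,h))|\ge c\|\iota\tau(g,h)\|_V$ for all such pairs.

Since $\Phi(1)=0$, the map $\iota\tau$ is injective on $A_1\times A_2\cong F_2\times F_2$. The group $\Delta=\Gamma\cap\iota\tau(A_1\times A_2)$ has finite index in the image. So it has (M) and satisfies (3.2). This proves case (a). ∎

## 5. A criterion for property (M)

Let $\Delta$ be finitely generated. Let $\Sigma(\Delta)$ be the set of nonzero homomorphisms $\chi:\Delta\to\mathbb R$ with the following property: any two vertices $x,y$ of the Cayley graph are joined by a path on which
$$\chi\le\max(\chi(x),\chi(y)).$$
Up to sign, this is the cone on the Bieri–Neumann–Strebel invariant.

It is enough to have the inequality up to a uniform additive constant. Indeed, one can apply the weaker form to $xs^n$ and $ys^n$, where $s$ is a generator or inverse generator with $\chi(s)<0$. In particular, the generating set does not matter.

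**Theorem C.** *Let $\Delta$ be finitely generated, and let $(p_1,p_2):\Delta\to A_1\times A_2$ be an epimorphism onto a product of two free groups. Let $\theta_i:A_i\to\mathbb R^2$ be homomorphisms whose images span $\mathbb R^2$. Suppose that*
$$\langle u_1,\theta_1p_1\rangle+\langle u_2,\theta_2p_2\rangle\in\Sigma(\Delta)\qquad\text{for all unit vectors }u_1,u_2\in\mathbb R^2 .$$
*Then $\Delta$ has property (M). In particular, by (2.2), it has a finitely generated subgroup with undecidable membership problem.*

The idea is to map each $A_i$ to the hyperbolic plane so that, at small scales, the map looks like $\theta_i$. The distance between the two images then looks locally like one of the given characters. This lets us imitate the proof that $\Sigma(\Delta)$ is open [BNS].

*Proof.* Give $\mathcal G=\mathrm{PSL}_2(\mathbb R)$ a left-invariant Riemannian metric. Fix a torsion-free cocompact lattice $R<\mathcal G$ and a point $o\in\mathbb H^2$. Identify $\mathbb R^2$ with $T_o\mathbb H^2$, and hence with the space of infinitesimal translations along geodesics through $o$. Let $\varepsilon>0$ be small.

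**Step 1: approximating $\theta_i$.** We drop the index $i$. We construct a finite-index subgroup $A'\le A$, a homomorphism $\psi:A'\to R$ and a map $\Psi:A\to\mathcal G$. They will satisfy $\Psi(1)=1$, $\Psi(a'a)=\psi(a')\Psi(a)$ for $a'\in A'$, and
$$\operatorname{dist}\big(\Psi(ab),\ \Psi(a)\exp(\varepsilon\theta(b))\big)=O(\varepsilon^2).\tag{5.1}$$
The implied constant depends on $b$, but not on $a$ or $\varepsilon$.

We use Lax's approximation of measure-preserving maps by permutations [La]. Partition the compact connected manifold $R\backslash\mathcal G$ into finitely many Borel sets of equal Haar measure and diameter at most $\varepsilon^2$. To obtain such a partition, start with a finer one, move small masses between neighbouring pieces to make all normalized measures rational, and subdivide.

Let $s$ belong to a free basis of $A$. Right translation by $\exp(\varepsilon\theta(s))$ preserves the measure. By Hall's marriage theorem, there is a permutation $\sigma_s$ of the pieces such that the translate of each piece $D$ meets $\sigma_s(D)$.

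Choose one point in each piece, including the identity coset, and let $Y\subset\mathcal G$ be the preimage of this finite set. Right translations by elements of a compact set are uniformly Lipschitz. So $\sigma_s$ lifts to an $R$-equivariant permutation $y\mapsto y\cdot s$ of $Y$ such that $y\cdot s$ is within $O(\varepsilon^2)$ of $y\exp(\varepsilon\theta(s))$. The same estimate then holds for $s^{-1}$.

Since $A$ is free, this defines a right action of $A$ on $Y$ that commutes with $R$. Put
$$\Psi(a)=1\cdot a,\qquad A'=\Psi^{-1}(R),\qquad\psi=\Psi|_{A'}.$$
The group $A'$ is a point stabilizer for the action on the finite set $R\backslash Y$. Estimate (5.1) follows by induction on the length of $b$, because $\exp(\varepsilon\xi)\exp(\varepsilon\xi')$ is within $O(\varepsilon^2)$ of $\exp(\varepsilon(\xi+\xi'))$.

**Step 2: first variation.** On the region $d\ge\frac12$, the distance function $d$ on $\mathbb H^2\times\mathbb H^2$ has unit gradient in each variable and bounded Hessian. So if $y,y'\in\mathcal G$ and $d(yo,y'o)\ge1$, there are unit vectors $u,u'$, depending only on $y,y'$, such that
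$$d(ygo,y'g'o)=d(yo,y'o)+\varepsilon\langle u,\xi\rangle+\varepsilon\langle u',\xi'\rangle+O(\varepsilon^2).\tag{5.2}$$
Here $\xi,\xi'$ range over a bounded set, and $g,g'$ are within $O(\varepsilon^2)$ of $\exp(\varepsilon\xi),\exp(\varepsilon\xi')$. The error is uniform in $y,y'$.

We deduce that $\psi(A')$ has finite index in $R$ for small $\varepsilon$. Since $\theta(A)$ spans, there is $c>0$ such that every unit vector $u$ satisfies $\langle u,\theta(s)\rangle\le-c$ for some basis element or inverse $s$. If $\Psi(a)o$ is at distance at least $1$ from a given point, then some $\Psi(as)o$ is closer to it by at least $c\varepsilon/2$. So $\Psi(A)o$ is $1$-dense in $\mathbb H^2$. This set is a finite union of $\psi(A')$-orbits. Hence $\psi(A')$ is cocompact, and has finite index in $R$.

**Step 3: a height function.** Let $\mathcal K\subset\Sigma(\Delta)$ be the compact set of characters in the hypothesis. Let $B(\ell)$ be the ball of radius $\ell$ about $1$ in $\Delta$. By compactness, there are integers $\ell>\ell_0$ such that for every $\chi\in\mathcal K$:

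* $\chi$ takes a value at most $-6$ on $B(\ell_0)$;
* any $x,y\in B(\ell_0+1)$ are joined by a path in $B(\ell)$ on which $\chi<\max(\chi(x),\chi(y))+1$.

For the second item, note that a path which works for $\chi$ also works for all nearby characters. The numbers $\ell_0,\ell$ do not depend on $\varepsilon$.

Define a Lipschitz function on $\Delta$ by
$$\eta(g)=\varepsilon^{-1}d\big(\Psi_1(p_1g)o,\ \Psi_2(p_2g)o\big).$$
By (5.1) and (5.2), we can fix $\varepsilon$ so small that the following holds. Whenever $\eta(g)\ge1/\varepsilon$, there is $\chi_g\in\mathcal K$ with
$$|\eta(gx)-\eta(g)-\chi_g(x)|\le1\qquad\text{for all }x\in B(\ell).\tag{5.3}$$

**Step 4: lowering paths.** If $\eta(g)\ge1/\varepsilon$, choose $\hat g\in gB(\ell_0)$ with $\eta(\hat g)\le\eta(g)-5$. Otherwise put $\hat g=g$. Let $g,g'$ be adjacent vertices with $\eta(g)\ge\eta(g')$.

Suppose first that $\eta(g')\ge1/\varepsilon$. Then $g^{-1}\hat g$ and $g^{-1}\hat g'$ lie in $B(\ell_0+1)$, and $\chi_g\le-4$ at both by (5.3). Join them by a path in $B(\ell)$ on which $\chi_g<-3$. Its translate by $g$ joins $\hat g$ to $\hat g'$, and on it $\eta\le\eta(g)-2$.

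If instead $\eta(g')<1/\varepsilon$, join $\hat g'=g'$ to $\hat g$ by a path of length at most $\ell_0+1$. On this path $\eta\le K_0$, for a constant $K_0$ independent of the edge.

Thus a path of maximal height $K$ between two points of height $0$ can be replaced by one with the same endpoints and maximal height at most $\max(K_0,K-2)$. By iteration, all points of height $0$ lie in one component $\mathcal C$ of the subgraph spanned by $\{\eta\le K_0\}$.

**Step 5: the equalizer.** On $\Delta'=p_1^{-1}(A_1')\cap p_2^{-1}(A_2')$ put $\pi_i=\psi_ip_i$, and let $E$ be the equalizer of $\pi_1$ and $\pi_2$. The function $\eta$ vanishes on $E$ and is invariant under left multiplication by $E$. So $E$ preserves $\mathcal C$.

Write $g\in\Delta$ as $g'c$, with $g'\in\Delta'$ and $c$ in a fixed finite set. Then
$$\varepsilon\eta(g)=d\big(\Psi_1(p_1c)o,\ \pi_1(g')^{-1}\pi_2(g')\Psi_2(p_2c)o\big).$$
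Since $R$ is discrete, the bound $\eta(g)\le K_0$ leaves finitely many possibilities for $\pi_1(g')^{-1}\pi_2(g')$. This element determines the coset $Eg'$. So $E$ acts freely on the connected graph $\mathcal C$ with finite quotient, and is finitely generated.

By Step 2, the image $\psi_1(A_1')\times\psi_2(A_2')$ of $(\pi_1,\pi_2)$ contains $R_0\times R_0$ for some finite-index $R_0\le R$. The preimage of $R_0\times R_0$ has finite index in $\Delta$ and carries an $R_0$-pair. The closed surface group $R_0$ maps onto $F_2$, so Lemma 2.1(1) completes the proof. ∎

## 6. Real hyperbolic 4-space

**Proposition 6.1.** *The group $\mathrm{SO}(4,1;\mathbb Z)$ has a subgroup with property (M) whose limit set is not all of $\partial\mathbb H^4$.*

### The reflection group

For $x\in\mathbb Z^3$, let $\rho_x$ be the inversion in the sphere of centre $x$ and radius $1/\sqrt2$. Regard it as a reflection of the upper half-space $\mathbb H^4$. Two of these spheres are orthogonal if $|x-y|=1$. Otherwise they are tangent or disjoint.

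By Poincaré's polyhedron theorem, the $\rho_x$ generate the right-angled Coxeter group
$$W=\langle\rho_x\mid\rho_x^2=1,\ \rho_x\rho_y=\rho_y\rho_x\text{ for }|x-y|=1\rangle,$$
and the region outside the hemispheres is a fundamental domain. Integer translations preserve this region, so $W\rtimes\mathbb Z^3$ is discrete. The point $(\frac12,\frac12,\frac12)$ lies outside all the closed balls. A small neighbourhood of it is disjoint from all its other translates, so it is not a limit point.

To see that the group is integral, use the form $q(y,a,b)=|y|^2-ab$ on $\mathbb Q^3\oplus\mathbb Q^2$. It is rationally equivalent to the standard form of signature $(4,1)$. The boundary point $y$ corresponds to the null vector $(y,1,|y|^2)$. The inversion $\rho_x$ is the reflection in $v_x=(x,1,|x|^2-\frac12)$, namely
$$(y,a,b)\mapsto(y,a,b)-\big(4x\cdot y-a(2|x|^2-1)-2b\big)v_x .$$
Translation by $x$ is $(y,a,b)\mapsto(y+ax,\ a,\ b+2x\cdot y+a|x|^2)$. Both maps preserve the lattice $\mathbb Z^4\oplus\frac12\mathbb Z$. So a finite-index subgroup of $W\rtimes\mathbb Z^3$ lies in $\mathrm{SO}(4,1;\mathbb Z)$. It remains to prove (M).

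### A colouring of the cubic grid

Let $e_0,e_1,e_2$ be the standard basis of $\mathbb Z^3$, indexed modulo $3$. Put
$$t(x)=x_0+x_1+x_2,\qquad c(x)=x_1+2x_2\bmod3.$$
Adding $e_j$ increases $t$ by $1$ and $c$ by $j$. Call $x$ even or odd according to the parity of $t(x)$.

Identify $\mathbb R^2$ with $\mathbb C$, and put $\omega=e^{2\pi i/3}$. Choose a sequence $(z_t)_{t\in\mathbb Z}$ of twelfth roots of unity, of period $288$, in which every ordered pair occurs as some $(z_{2m},z_{2m+1})$. Define
$$\zeta(x)=z_{t(x)}\,\omega^{c(x)}.$$
Both $\zeta$ and parity are invariant under $\Lambda=288\,\mathbb Z^3$.

**Lemma 6.2.** *For any unit vectors $u_1,u_2$, the set*
$$D=\{x\text{ even}:\langle u_1,\zeta(x)\rangle<0\}\cup\{x\text{ odd}:\langle u_2,\zeta(x)\rangle<0\}$$
*spans a connected subgraph of the grid. Every point of $\mathbb Z^3$ has a neighbour in $D$.*

*Proof.* We have $D=\{x:c(x)\in I_{t(x)}\}$ for certain sets $I_t\subset\mathbb Z/3$. Each $I_t$ is nonempty, since the three vectors $z_t\omega^j$ span the plane and sum to zero. The three points $x+e_j$ take all values of $c$, so one of them lies in $D$.

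The lattice $\Lambda_0=\{x:t(x)=0,\ c(x)=0\}$ acts on $D$. The quotient graph has vertices $(t,j)$ with $j\in I_t$, and every vertex at level $t$ is adjacent to every vertex at level $t+1$. So the quotient is connected, and $\Lambda_0$ permutes the components of $D$ transitively. As $\Lambda_0$ is abelian, all components have the same stabilizer.

Fix $j\in\mathbb Z/3$. Multiplication by a twelfth root of unity can bring the bisector of $\omega^j$ and $\omega^{j+1}$ within $15^\circ$ of any prescribed direction. Both vectors are then within $75^\circ$ of that direction. Hence there is an even $t$ with $I_t\supset\{0,1\}$ and $I_{t+1}\supset\{j,j+1\}$.

Start at a point of level $t$ with $c=0$. The steps $+e_j,\ -e_{j-1},\ +e_j,\ -e_{j+1}$ stay in $D$. So the stabilizer contains $2e_j-e_{j-1}-e_{j+1}$. These three vectors generate $\Lambda_0$. Hence $D$ is connected. ∎

### Applying Theorem C

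Let $\hat A$ be the free product of twelve groups of order two, with generators $b_\zeta$ indexed by the twelfth roots of unity. Let $b_\zeta$ act on $\mathbb C$ by $z\mapsto\zeta-z$. The subgroup $A$ of words of even length is free and acts by translations. So $\theta(a)=a(0)$ is a homomorphism on $A$, and its image spans $\mathbb R^2$.

Define an epimorphism $(p_1,p_2):W\rtimes\Lambda\to\hat A\times\hat A$ that kills $\Lambda$ and sends
$$\rho_x\mapsto(b_{\zeta(x)},1)\quad(x\text{ even}),\qquad\rho_x\mapsto(1,b_{\zeta(x)})\quad(x\text{ odd}).$$
Let $\Delta$ be the preimage of $A\times A$. It has finite index in $W\rtimes\mathbb Z^3$. We check the hypothesis of Theorem C, with $\theta_1=\theta_2=\theta$, by Morse theory in the style of [BB, JNW].

Fix unit vectors $u_1,u_2$. For $g\in W\rtimes\Lambda$ put
$$\eta(g)=\langle u_1,p_1(g)(0)\rangle+\langle u_2,p_2(g)(0)\rangle.$$
Then $\chi=\eta|_\Delta$ is the character to be tested, and $\eta(\delta g)=\chi(\delta)+\eta(g)$ for $\delta\in\Delta$.

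Bounded errors do not matter in the definition of $\Sigma$. So we may work with $\eta$ on the Cayley graph of $W\rtimes\Lambda$, using a basis of $\Lambda$ and one $\rho_x$ from each $\Lambda$-orbit as generators. The function $\eta$ is constant on cosets $g\Lambda$. For any $x\in\mathbb Z^3$, the step $g\to g\rho_x$ is therefore realized by a path that takes only the values $\eta(g)$ and $\eta(g\rho_x)$. So it suffices to join any $g,g'\in W$ by such steps while keeping $\eta\le\max(\eta(g),\eta(g'))$.

We have
$$\eta(g\rho_x)-\eta(g)=\pm\langle u_i,\zeta(x)\rangle,$$
where $i=1$ for even $x$ and $i=2$ for odd $x$, and the sign is the linear part of $p_i(g)$. Hence Lemma 6.2 applies to
$$D(g)=\{x:\eta(g\rho_x)<\eta(g)\}.$$
Every descending step descends by at least a fixed $\kappa>0$. Adjacent points $x,y$ have opposite parity, so
$$\eta(g\rho_x\rho_y)-\eta(g\rho_x)=\eta(g\rho_y)-\eta(g).\tag{6.1}$$

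Take a path $g=g_0,\dots,g_n=g'$ with $g_{j+1}=g_j\rho_{x_j}$, and let $K$ be its maximal height. Choose $y_j\in D(g_j)$ adjacent to $x_j$. Then $y_j\in D(g_{j+1})$ by (6.1), and the step $\rho_{x_j}$ joins $g_j\rho_{y_j}$ to $g_{j+1}\rho_{y_j}$.

For $0<j<n$, join $y_{j-1}$ to $y_j$ inside $D(g_j)$. Each edge $yy'$ of this connection gives a path
$$g_j\rho_y,\quad g_j\rho_y\rho_{y'},\quad g_j\rho_{y'}$$
of height at most $\eta(g_j)-\kappa$. Together these pieces form a path of height at most $K-\kappa$ from a lower neighbour of $g$ to a lower neighbour of $g'$.

Repeat until the path lies below $\max(\eta(g),\eta(g'))$. Its endpoints are reached from $g$ and $g'$ by descending paths. Thus $\chi\in\Sigma(\Delta)$, and Theorem C proves Proposition 6.1. ∎

## 7. The complex hyperbolic plane

**Proposition 7.1.** *The group $\mathrm{SU}(2,1;\mathbb Z[i])$ has property (M).*

We use three standard facts about $\Sigma$ [BNS, St].

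* The set $\Sigma(\Delta)$ is open in $\mathrm{Hom}(\Delta,\mathbb R)$.
* It contains every nonzero character with finitely generated kernel.
* Let $\Delta$ be generated by finitely generated subgroups $\Delta_1,\dots,\Delta_n$. If $\chi|_{\Delta_j}\in\Sigma(\Delta_j)$ for all $j$, and $\chi$ is nonzero on $\bigcap_j\Delta_j$, then $\chi\in\Sigma(\Delta)$.

We also use the following case of the Deligne–Mostow uniformization, for the weights $(\frac12,\frac12,\frac12,\frac14,\frac14)$; see [DM, §§10–12, 14] and [Th].

> Let $S=\mathbb P^1(\mathbb C)\setminus\{0,1,\infty\}$ and $\mathcal M=\{(x,y)\in S^2:x\ne y\}$. Let $\Pi$ be the quotient of $\pi_1(\mathcal M)$ by the fourth powers of the meridians of the six lines $x\in\{0,1,\infty\}$, $y\in\{0,1,\infty\}$, and the square of the meridian of $x=y$. Then the hypergeometric monodromy identifies $\Pi$ with a lattice in $\mathrm{PU}(2,1)$ commensurable with $\mathrm{PU}(2,1;\mathbb Z[i])$.

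*Proof of Proposition 7.1.* It suffices to show that $\Pi$ has (M). Let
$$T=\langle\gamma_0,\gamma_1,\gamma_\infty\mid\gamma_0^4,\ \gamma_1^4,\ \gamma_\infty^4,\ \gamma_0\gamma_1\gamma_\infty\rangle,$$
a hyperbolic triangle group. The inclusion $\mathcal M\subset S^2$ is surjective on fundamental groups, so it induces an epimorphism $(r_1,r_2):\Pi\to T\times T$. These are forgetful maps of the kind studied in [De].

The first projection $\mathcal M\to S$ is a fibre bundle whose fibre is a four-punctured sphere. The image $N$ of the fibre group in $\Pi$ is finitely generated and normal. The defining relations give $\Pi/N=T$. Hence $\ker r_1=N$.

Choose a closed surface group $T_0$ of finite index in $T$, and an epimorphism $\kappa:T_0\to F_2$. Let $\Delta$ be the preimage of $T_0\times T_0$, and put $p_i=\kappa r_i$. Then $(p_1,p_2)$ maps $\Delta$ onto $F_2\times F_2$. The normal subgroup $N_0=N\cap\Delta$ is finitely generated, with $p_1(N_0)=1$ and $p_2(N_0)=F_2$. Let $\theta:F_2\to\mathbb Z^2$ be the abelianization.

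We now argue as in [KW]. Fix a unit vector $u_1$, and put $\alpha=\langle u_1,\theta p_1\rangle$. Choose $t_1,\dots,t_n$ that generate $\Delta$ modulo $N_0$, with every $\alpha(t_j)\ne0$. Put $\Delta_j=N_0\rtimes\langle t_j\rangle$. The restriction $\alpha|_{\Delta_j}$ has kernel $N_0$, so it lies in $\Sigma(\Delta_j)$. By the first and third facts, $\alpha$ has a neighbourhood in which every character that is nonzero on $N_0$ lies in $\Sigma(\Delta)$.

The circle of vectors $u_1$ is compact. So for some $\epsilon>0$, all characters
$$\langle u_1,\theta p_1\rangle+\epsilon\langle u_2,\theta p_2\rangle\qquad(|u_1|=|u_2|=1)$$
lie in these neighbourhoods. They are nonzero on $N_0$, so they lie in $\Sigma(\Delta)$. Apply Theorem C with $\theta_1=\theta$ and $\theta_2=\epsilon\theta$. ∎

## 8. Completion of the proofs

### Proof of Theorem A in case (b)

Let $\iota:L\to G$ be the given homomorphism, with $L=\mathrm{Spin}(4,1)$ or $\mathrm{SU}(3,1)$. Its kernel is finite.

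An arithmetic subgroup of $L$ contains a torsion-free group $\Delta$ with (M) whose limit set is a proper subset of the boundary sphere. For $\mathrm{Spin}(4,1)$, lift a finite-index subgroup of the group in Proposition 6.1. For $\mathrm{SU}(3,1)$, use Proposition 7.1 and the inclusion $\mathrm{SU}(2,1)<\mathrm{SU}(3,1)$. After passing to finite index, $\iota$ embeds $\Delta$ in $\Gamma$. We omit $\iota$ from the notation.

Since $L$ is $\mathbb Q$-isotropic, its Lie algebra contains a rational triple $(e,X,f)$. Since $L$ has real rank one, the associated parabolic $P<L(\mathbb R)$ is the stabilizer of a boundary point $\xi$, and $L(\mathbb R)=P\sqcup PwP$. The group $L(\mathbb Q)$ is dense in $L(\mathbb R)$. So we may conjugate the triple to ensure that $\xi$ is not a limit point of $\Delta$. Use this triple in Section 3.

By the Cartan decomposition, every sequence of distinct elements of $\Delta$ has a subsequence of the form
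$$\delta_n=k_n\exp(t_nX)\,w\,k_n',\qquad t_n\to\infty,\quad k_n\to k,\quad k_n'\to k'.$$
Both $k\xi$ and $k'^{-1}\xi$ are limit points. So $k,k'\notin P$, and $\Phi(k)\Phi(k')\ne0$ by (3.1).

On $V$, the operators $e^{-dt}\exp(tX)w$ converge to $c_1\,v\otimes\varphi$ for some $c_1\ne0$. Hence $e^{-dt_n}\|\delta_n\|_V$ is bounded, while
$$e^{-dt_n}\Phi(\delta_n)\to c_1\Phi(k)\Phi(k')\ne0 .$$
It follows that, for some $c>0$, the inequality (3.2) has only finitely many exceptions. By residual finiteness, a finite-index subgroup of $\Delta$ contains none of them. This subgroup still has (M). Lemma 3.1 and Proposition 2.2 finish the proof. ∎

### Proof of Theorem B

The membership statements follow from Propositions 6.1 and 7.1 and from (2.2), which uses only property (M).

For the last statement, take an $F_2$-pair $\pi$ on a torsion-free finite-index subgroup $\Delta<\mathrm{SU}(2,1;\mathbb Z[i])$. By the Adian–Rabin construction [Mi2, §3], there is a computable sequence of finite two-generator presentations of groups $Q_m$ for which finiteness is undecidable. Lemma 2.1(1) gives computable finite generating sets for the equalizers $M_m$ of the induced $Q_m$-pairs. Their indices are $[\Delta:M_m]=|Q_m|$.

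Since $\mathrm{SU}(2,1)$ is almost simple, every nontrivial normal subgroup of $\Delta$ is Zariski dense. In particular, two such subgroups cannot commute, so $\Delta\not\cong F_2\times F_2$. Thus $\ker\pi$ is nontrivial and Zariski dense. Every $M_m$ contains it. ∎

## 9. Sharpness and remaining cases

Both problems are decidable in $\mathrm{SO}(n,1;\mathbb Z)$ for $n\le3$. For $n\le2$ the group is virtually free. For $n=3$, membership is decidable by [FW], and finite index can be certified by coset enumeration.

For $n=3$, a finitely generated subgroup $H$ of infinite index is virtually a fibre group or virtually a retract [AFW]. So some torsion-free finite-index subgroup $K$ of the lattice admits one of the following:

* an epimorphism to $\mathbb Z$ that kills $H\cap K$;
* an endomorphism that fixes $H\cap K$ pointwise and kills a nontrivial element.

Either is a finite certificate of infinite index, and one can search for such certificates. Hence the arithmeticity problem for $\mathrm{SO}(n,1;\mathbb Z)$ is decidable if and only if $n\le3$.

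Among simple Chevalley groups over $\mathbb Z$, the problem is decidable in type $A_1$. Theorem A shows that it is undecidable in all other types except possibly $A_2$, $B_2$, $G_2$ and $C_3$. This paper does not settle those four cases, namely $\mathrm{SL}_3(\mathbb Z)$, $\mathrm{Sp}_4(\mathbb Z)$, $G_2(\mathbb Z)$ and $\mathrm{Sp}_6(\mathbb Z)$.

## References

* [AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-manifold groups*, EMS, 2015.
* [BB] M. Bestvina, N. Brady, Morse theory and finiteness properties of groups, *Invent. Math.* 129 (1997).
* [BG] M. Bridson, F. Grunewald, Grothendieck's problems concerning profinite completions and representations of groups, *Ann. of Math.* 160 (2004).
* [BK] E. Breuillard, G. Kocharyan, Undecidability of the stabilizer and zero-in-the-corner problems for matrix groups, arXiv:2403.14875.
* [BNS] R. Bieri, W. Neumann, R. Strebel, A geometric invariant of discrete groups, *Invent. Math.* 90 (1987).
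* [BrT] C. Brav, H. Thomas, Thin monodromy in Sp(4), *Compos. Math.* 150 (2014).
* [BT] A. Borel, J. Tits, Groupes réductifs, *Publ. Math. IHÉS* 27 (1965).
* [De] M. Deraux, Forgetful maps between Deligne–Mostow ball quotients, arXiv:0811.4286.
* [DF] A. Detinko, D. Flannery, Practical computation with linear groups over infinite domains, arXiv:1805.07587.
* [DFH1] A. Detinko, D. Flannery, A. Hulpke, Zariski density and computing in arithmetic groups, arXiv:1611.05921.
* [DFH2] A. Detinko, D. Flannery, A. Hulpke, Algorithms for experimenting with Zariski dense matrix groups over number fields, arXiv:2605.23798.
* [DGK] J. Danciger, F. Guéritaud, F. Kassel, Combination theorems in convex projective geometry, arXiv:2407.09439.
* [DM] P. Deligne, G. D. Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, *Publ. Math. IHÉS* 63 (1986).
* [FW] S. Friedl, H. Wilton, The membership problem for 3-manifold groups is solvable, *Algebr. Geom. Topol.* 16 (2016).
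* [GDF] W. de Graaf, A. Detinko, D. Flannery, Integrality and arithmeticity of solvable linear groups, *J. Symbolic Comput.* 68 (2015).
* [Hi] G. Higman, A finitely generated infinite simple group, *J. London Math. Soc.* 26 (1951).
* [JNW] K. Jankiewicz, S. Norin, D. Wise, Virtually fibering right-angled Coxeter groups, *J. Inst. Math. Jussieu* 20 (2021).
* [Ka] I. Kazachkov, The membership problem for right-angled Artin groups and mapping class groups, arXiv:2611.37215.
* [KDK] M. Kapovich, A. Detinko, A. Kontorovich, List of problems on discrete subgroups of Lie groups and their computational aspects, *Contemp. Math.* 783 (2023).
* [KW] R. Kropholler, G. Walsh, Incoherence and fibering of many free-by-free groups, *Ann. Inst. Fourier* 72 (2022).
* [La] P. Lax, Approximation of measure preserving transformations, *Comm. Pure Appl. Math.* 24 (1971).
* [Mi1] C. F. Miller III, *On group-theoretic decision problems and their classification*, Ann. of Math. Studies 68, 1971.
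* [Mi2] C. F. Miller III, Decision problems for groups: survey and reflections, *MSRI Publ.* 23 (1992).
* [Mih] K. A. Mihailova, The occurrence problem for direct products of groups, *Dokl. Akad. Nauk SSSR* 119 (1958).
* [MS] G. Margulis, G. Soifer, Maximal subgroups of infinite index in finitely generated linear groups, *J. Algebra* 69 (1981).
* [PR] V. Platonov, A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.
* [Sa] P. Sarnak, Notes on thin matrix groups, *MSRI Publ.* 61 (2014).
* [St] R. Strebel, Notes on the Sigma invariants, arXiv:1204.0214.
* [SV] S. Singh, T. N. Venkataramana, Arithmeticity of certain symplectic hypergeometric groups, *Duke Math. J.* 163 (2014).
* [Th] W. Thurston, Shapes of polyhedra and triangulations of the sphere, *Geom. Topol. Monogr.* 1 (1998).
* [YZ] J. Yang, X. Zhang, Undecidability of free generation by two integral matrices, arXiv:2612.10525.
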